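\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On the uniqueness of Ter-Martirosyan--Skornyakov Hamiltonians\\ for arbitrarily many fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $N+M$ fermions of two species in three dimensions we study whether the Ter-Martirosyan--Skornyakov contact condition determines a self-adjoint Hamiltonian. If $N,M\geqslant2$ and the condition is imposed on one colliding pair at a time, it never does: the deficiency indices are infinite. If it is also imposed, in product form, where disjoint pairs collide simultaneously, then essential self-adjointness at all scattering lengths is equivalent to a Hardy inequality with constant one in every subsystem of at least three particles. We prove these inequalities for equal masses, and for an interval of mass ratios independent of $N$ and $M$. In particular, the spin-$\frac12$ Fermi gas with zero-range interaction is essentially self-adjoint for every particle number and scattering length, and admits no three-body or many-body parameter.
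\end{abstract}

\noindent
{\bf Keywords:} Point interactions, essential self-adjointness, Ter-Martirosyan--Skornyakov operators, unitary Fermi gas, Hardy inequalities.

\section{Introduction}

A zero-range interaction is specified by a boundary condition. The particles move freely as long as they are apart, and the wave-function is proportional to $|r|^{-1}+\alpha+o(1)$ when the relative position $r$ of an interacting pair tends to zero. This is the Ter-Martirosyan--Skornyakov (TMS), or Bethe--Peierls, condition, and $-1/\alpha$ is the scattering length.

The condition says nothing about configurations in which more than two particles take part in collisions. It is therefore not clear that it determines the dynamics. For two-component Fermi gases it is commonly assumed that it does, and the universality of the unitary gas rests on this assumption.

Michelangeli and Ottolini \cite{MO} asked when the TMS condition is a \emph{condition of self-adjointness}. They showed that it always is for two particles. For two fermions and a third particle they constructed a symmetric operator on the charge space $H^{-1/2}(\R^3)$, modified in the sector $\ell=0$, whose self-adjoint extensions yield TMS Hamiltonians \cite[Proposition 5]{MO}. They left open how many such extensions there are.

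We address the question for $N$ fermions of unit mass and $M$ fermions of mass $m$, with $N$ and $M$ arbitrary and with no angular sector modified. Our results are the following.
\begin{itemize}
\item[1.] For $N,M\geqslant2$ the TMS condition at simple collisions is \emph{never} a condition of self-adjointness (Theorem \ref{thm:bare}). An ambiguity remains where two disjoint pairs collide at different places. We remove it by requiring that such pairs behave independently, and we call the resulting symmetric operator $\dot H_\alpha$. For $M=1$ this requirement is void.
\item[2.] For any $m$, the operators $\dot H_\alpha$ are all essentially self-adjoint \emph{if and only if} every subsystem of at least three particles has Hardy constant at least one (Theorem \ref{thm:crit}). The borderline case is included.
\item[3.] There is $\delta>0$ such that $\dot H_\alpha$ \emph{is essentially self-adjoint for all $N$, $M$ and $\alpha$ whenever $|m-1|\leqslant\delta$} (Theorem \ref{thm:main}). This is the main result.
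\end{itemize}

Section \ref{sec:history} reviews earlier work and the ideas we borrow from it. Section \ref{sec:model} introduces the operators and contains the first result, and Section \ref{sec:crit} contains the second. The Hardy constants are estimated in Section \ref{sec:equal} for equal masses and in Section \ref{sec:near} for nearly equal masses. Section \ref{sec:end} discusses consequences and what remains open. Two approximation arguments are deferred to the Appendices.

\section{A retrospective on the uniqueness problem}\label{sec:history}

The contact condition goes back to Bethe and Peierls \cite{BP} and was applied to three particles by Skornyakov and Ter-Martirosyan \cite{STM}. Minlos and Faddeev \cite{MF} found that for three bosons it leaves a free parameter.

For the $2+1$ fermionic system the situation depends on the mass. Correggi, Dell'Antonio, Finco, Michelangeli and Teta proved stability for $m>m^*\approx1/13.607$ \cite{C12}. For $m^*<m<m^{**}\approx1/8.62$ they constructed a family of distinct TMS Hamiltonians at $\alpha=0$ \cite{C15}. Minlos studied the charge operator in $L^2$ \cite{Min}. Michelangeli and Ottolini identified the appropriate charge space \cite{MO} and conjectured uniqueness for $m\geqslant m^{**}$ \cite{MO2}.

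For larger systems the rigorous literature is mostly concerned with lower bounds for the quadratic form of \cite{FT}. Moser and Seiringer proved stability of the $N+1$ system for $m\geqslant0.36$, and $H^{3/2}$-regularity of the charges in the domain of the associated operator for $m\geqslant0.82$ \cite{MS}. They also proved stability of the $2+2$ system for $0.58\leqslant m\leqslant1.73$ \cite{MS2}. These thresholds are evaluated numerically. Very recently Goto \cite{Goto} proved stability for all $N$ and $M$ at equal masses. A lower bound provides one Hamiltonian, the Friedrichs extension, but the range $m^*<m<m^{**}$ shows that it does not imply uniqueness. To our knowledge, no uniqueness theorem for general $N$ and $M$ has been published.

In the physical literature each cluster is assigned a scaling exponent $s$, related to its energy in a harmonic trap, and an additional parameter is expected when $s<1$ \cite{WC,NST}. The inequality $s>1$ at equal masses is accepted on the basis of exact three-body solutions and numerical computations \cite{Blume}. Our Hardy constant plays the role of $s^2$, so that Theorems \ref{thm:crit} and \ref{thm:main} prove these two expectations.

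Several ingredients come from earlier work. The last step of the sufficiency proof in Theorem \ref{thm:crit} is an Agmon-type argument in the manner of Nenciu and Nenciu \cite{NN}. The three-body computation uses Efimov's hyperangular solutions \cite{Ef}. Lemma \ref{lem:srp} relies on Lieb's spin-reflection positivity \cite{Lieb} and follows \cite[Section 2]{Goto}, with a different comparison matrix. Formula \eqref{eq:tan} is a heat-kernel version of Tan's energy relation \cite{Tan,MS}.

\section{TMS operators for the $N+M$ fermionic system}\label{sec:model}

\subsection{The model}

Let $N,M\geqslant1$ and $n=N+M$. We equip $\R^{3n}$ with the squared norm $\sum_i|x_i|^2+m\sum_j|y_j|^2$, so that the free Hamiltonian $-\sum_i\Delta_{x_i}-m^{-1}\sum_j\Delta_{y_j}$ is $-\Delta$. Let $X$ be the subspace on which the centre of mass vanishes, $d=3n-3$ its dimension, $R$ the norm on $X$, and $S$ its unit sphere. The Hilbert space $\cH$ consists of the functions in $L^2(X)$ that are antisymmetric in the $x$'s and in the $y$'s.

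For a pair $\sigma=(i,j)$ set
\[
r_\sigma:=\sqrt{\tfrac{m}{m+1}}\,(x_i-y_j),\qquad\Gamma_\sigma:=\{r_\sigma=0\}.
\]
The components of $r_\sigma$ are orthonormal coordinates on $\Gamma_\sigma^\perp$. A \emph{matching} $\fm$ is a possibly empty set of mutually disjoint pairs; the corresponding spaces $\Gamma_\sigma^\perp$ are mutually orthogonal. Put $X_\fm:=X\setminus\bigcup_{\tau\notin\fm}\Gamma_\tau$. We consider the functions
\begin{equation}\label{eq:core}
\chi\prod_{\sigma\in\fm}\frac{e^{\alpha|r_\sigma|}}{|r_\sigma|},\qquad
\chi\in C_0^\infty(X_\fm),\qquad\nabla_{r_\sigma}\chi=0\ \text{ on }\Gamma_\sigma\quad(\sigma\in\fm),
\end{equation}
where $\alpha\in\R$. Each of them satisfies the TMS condition
\begin{equation}\label{eq:TMS}
\psi=\big(|r_\sigma|^{-1}+\alpha\big)\xi_\sigma+O(|r_\sigma|)\qquad\text{in }L^2(\Gamma_\sigma)
\end{equation}
for every $\sigma$. Each vanishes near the configurations in which two fermions of one species meet a fermion of the other. The Laplacian of \eqref{eq:core}, computed away from the hyperplanes, is square-integrable.

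Let $\cD_\alpha$ be the intersection with $\cH$ of the linear span of the functions \eqref{eq:core}. Let $\cD_\alpha^{(1)}$ be defined in the same way using only matchings with at most one pair. We denote by $\dot H_\alpha$ and $\dot H_\alpha^{(1)}$ the operators with these domains that act as $-\Delta$ away from the hyperplanes. They are densely defined, and they are symmetric by Lemma \ref{lem:form} below. They coincide if $\min(N,M)=1$.

\begin{remark}\label{rem:weak}
Every $g$ in the domain of $(\dot H_\alpha^{(1)})^*$ satisfies the TMS condition at simple collisions, in the sense of distributions. Indeed, let $\zeta\in C_0^\infty(\Gamma_\sigma)$ be supported away from the other hyperplanes, and let $g_\zeta(r_\sigma):=\int_{\Gamma_\sigma}g(r_\sigma,z)\zeta(z)\,\ud z$. Near the origin $g_\zeta$ belongs to the domain of the two-body adjoint, so $g_\zeta=c_1/|r_\sigma|+c_2+o(1)$ \cite[Section 3]{MO}. Testing against \eqref{eq:core} with $\fm=\{\sigma\}$ gives $c_2=\alpha c_1$.
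\end{remark}

\subsection{The energy form}

Let $w_\fm:=\prod_{\sigma\in\fm}|r_\sigma|^{-1}$. Let $\cF^\circ$ be the span of the functions $w_\fm\chi$ with $\chi$ Lipschitz and compactly supported in $X_\fm$, and let $\cF:=\cF^\circ\cap\cH$. Then $\cD_\alpha\subset\cF$ for all $\alpha$. With $X^\varepsilon:=\{|r_\sigma|>\varepsilon\text{ for all }\sigma\}$, define
\[
E[\psi]:=\lim_{\varepsilon\to0}\Big(\int_{X^\varepsilon}|\nabla\psi|^2-\frac1\varepsilon\int_{\partial X^\varepsilon}|\psi|^2\Big),\qquad
Q[\psi]:=\lim_{\varepsilon\to0}\int_{\partial X^\varepsilon}|\psi|^2,\qquad E_\alpha:=E+\alpha Q.
\]

A fine smooth partition of unity splits any $\psi\in\cF^\circ$ into finitely many pieces, any two of which either have disjoint supports or are of the form $w_\fm\chi$ with the same $\fm$. By polarisation, identities between local quadratic forms need therefore only be checked on functions $w_\fm\chi$.

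\begin{lemma}\label{lem:form}
\begin{itemize}
\item[(i)] The limits exist on $\cF^\circ$, and
\begin{equation}\label{eq:local}
E[w_\fm\chi]=\int w_\fm^2|\nabla\chi|^2,\qquad
Q[w_\fm\chi]=4\pi\sum_{\sigma\in\fm}\int_{\Gamma_\sigma}w_{\fm\setminus\{\sigma\}}^2|\chi|^2.
\end{equation}
\item[(ii)] For $\psi\in\cD_\alpha$ one has $\langle\psi,\dot H_\alpha\psi\rangle=E_\alpha[\psi]$.
\item[(iii)] For real Lipschitz $f$ one has $E_\alpha[f\psi]=\re E_\alpha(f^2\psi,\psi)+\|\psi\nabla f\|^2$.
\item[(iv)] For every $\psi\in\cF$ there are $\psi_k\in\cD_0$, supported in a fixed compact subset of $\bigcup_\fm X_\fm$, with $\psi_k\to\psi$ in $L^2$ and $E[\psi_k]\to E[\psi]$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $|\nabla(w_\fm\chi)|^2=w_\fm^2|\nabla\chi|^2+\nabla w_\fm\cdot\nabla(w_\fm|\chi|^2)$. The function $w_\fm$ is harmonic, and its outer normal derivative on $\partial X^\varepsilon\cap\operatorname{supp}\chi$ is $w_\fm/\varepsilon$. Integration by parts gives (i). For $\psi\in\cD_\alpha$ one has $\partial_{|r_\sigma|}\psi=(\alpha-|r_\sigma|^{-1})\psi+O(1)$ in $L^2(\Gamma_\sigma)$, so (ii) follows from Green's formula on $X^\varepsilon$. Identity (iii) holds before the limit is taken. Part (iv) is proved in Appendix \ref{app:dense}.
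\end{proof}

\subsection{Simultaneous collisions of two pairs}

\begin{theorem}\label{thm:bare}
If $N,M\geqslant2$, then $\dot H_\alpha^{(1)}$ has deficiency indices $(\infty,\infty)$ for all $m>0$ and $\alpha\in\R$.
\end{theorem}

\begin{proof}
Let $\sigma=(1,1)$ and $\tau=(2,2)$. Let $p\in Z:=\Gamma_\sigma\cap\Gamma_\tau$ be a configuration with no further coincidences. Near $p$, every $\psi\in\cD_\alpha$ equals $e^{\alpha|r_\sigma|+\alpha|r_\tau|}\chi/(|r_\sigma||r_\tau|)$ with a smooth $\chi(r_\sigma,r_\tau,z)$. For $\zeta\in C_0^\infty(Z)$ supported near $p$ put
\[
v(s,t):=\int_Z\int_{\mathbb S^2\times\mathbb S^2}\zeta(z)\,\chi(s\omega,t\omega',z)\,\ud\omega\,\ud\omega'\,\ud z.
\]
This function is smooth, and even in $s$ and in $t$, on a fixed square about the origin of $\R^2$. Write $\Delta_{r_\sigma}$ and $\Delta_{r_\tau}$ in polar coordinates and move $\Delta_z$ onto $\zeta$. On that square one obtains
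\[
\big\|\big(\partial_s^2+\partial_t^2+2\alpha\operatorname{sgn}(s)\partial_s+2\alpha\operatorname{sgn}(t)\partial_t\big)v\big\|_{L^2}+\|v\|_{L^2}
\leqslant K_\zeta\big(\|\dot H_\alpha\psi\|+\|\psi\|\big).
\]
By the interior elliptic estimate and the embedding $H^2\subset C^0$, the functional
\[
\psi\longmapsto v(0,0)=16\pi^2\int_Z\zeta(z)\chi(0,0,z)\,\ud z
\]
is continuous in the graph norm of $\dot H_\alpha$.

All these functionals vanish on $\cD_\alpha^{(1)}$. On $\cD_\alpha$, instead, $\chi(0,0,\cdot)$ can be any test function near $p$, because the permuted images of a small ball about $p$ are disjoint. Since $\dim Z\geqslant3$, the closure of $\dot H_\alpha$ is a symmetric extension of infinite dimension of the closure of $\dot H_\alpha^{(1)}$. Von Neumann's formula gives the claim.
\end{proof}

By Remark \ref{rem:weak}, each of the infinitely many self-adjoint extensions of $\dot H_\alpha^{(1)}$ obeys the TMS condition in every two-body channel. From now on we study $\dot H_\alpha$.

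\section{General criterion of self-adjointness}\label{sec:crit}

A \emph{subsystem} is a system of $N'+M'$ fermions with $1\leqslant N'\leqslant N$, $1\leqslant M'\leqslant M$, and the same $m$. For $n\geqslant3$ define the Hardy constant
\[
\kappa=\kappa_{N,M}(m):=\inf_{0\neq\psi\in\cF}\frac{E[\psi]}{\|\psi/R\|^2}\in[-\infty,\infty).
\]
By Lemma \ref{lem:form}(iv), the infimum may be taken over $\cD_0$. In this section $K$ denotes constants that may depend on the system and change from line to line, and $K_\alpha$ may also depend on $\alpha$.

\subsection{Polar coordinates and clusters}

Let $n\geqslant3$. There are forms $e$ and $q$ on the restrictions of $\cF$ to $S$ such that
\begin{equation}\label{eq:polar}
E_\alpha[\psi]=\|\partial_R\psi\|^2+\int_0^\infty(e+\alpha Rq)[\psi(R\,\cdot)]\,R^{d-3}\,\ud R.
\end{equation}
Indeed, \eqref{eq:local} gives \eqref{eq:polar} with
\[
e[w_\fm\chi]=\int_Sw_\fm^2\big(|\nabla_S\chi|^2-k(d-2-k)|\chi|^2\big),\qquad k=|\fm|,
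\]
and with $q$ given by the formula for $Q$ with $\Gamma_\sigma\cap S$ in place of $\Gamma_\sigma$. These expressions are consistent for different $\fm$, because \eqref{eq:polar} applied to products $\varphi(R)\Phi$ determines them. The sharp radial inequality $\|\partial_R\psi\|^2\geqslant\frac14(d-2)^2\|\psi/R\|^2$ shows that
\[
\kappa=e_0+\tfrac14(d-2)^2,\qquad e_0:=\inf_{\|\Phi\|=1}e[\Phi].
\]

Let $\cD_S$ be the set of restrictions of $\cD_0$ to $S$. If $\Phi\in\cD_S$ and $\varphi\in C_0^\infty(0,\infty)$, then $\varphi(R)\Phi\in\cD_0$. Hence
\[
\Lambda:=-\Delta_S+\tfrac14(d-2)^2,
\]
acting away from the hyperplanes, is symmetric on $\cD_S$ and has greatest lower bound $\kappa$.

Given $p\in X$, a \emph{cluster} of $p$ is a maximal set $C$ of particles that coincide at $p$ and include both species. The hyperplanes through $p$ are those of the pairs contained in a cluster. We have the orthogonal decomposition $X=Z\oplus\bigoplus_CX_C$, where $X_C$ is the internal configuration space of $C$, with norm $R_C$, and $p\in Z$. If $p\neq0$, every cluster is a proper subsystem.

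We call a ball about $p$ \emph{small} if its radius is at most one, it meets only hyperplanes through $p$, and its distinct images under permutations are disjoint. A \emph{bump at $p$} is a real smooth function of $|\cdot-p|^2$, equal to one near $p$ and compactly supported in a small open ball. Its \emph{orbit sum} is the sum of its distinct images under permutations.

The following two properties will be carried through an induction over subsystems. For all $\alpha\in\R$ and $\psi\in\cF$,
\begin{equation}\label{eq:SR}
E_\alpha[\psi]\geqslant-K\alpha^2\|\psi\|^2,\qquad
\|\mathbf 1_{\{R\leqslant1\}}R\partial_R\psi\|^2\leqslant K_\alpha\big(E_\alpha[\psi]+K_\alpha\|\psi\|^2\big).
\end{equation}
For $n=2$ both follow from \eqref{eq:local} and the trace inequality on a half-line.

\begin{lemma}\label{lem:lower}
Let $n\geqslant3$ and let \eqref{eq:SR} hold for all proper subsystems. Then $\kappa>-\infty$. If $\kappa\geqslant1$, then \eqref{eq:SR} holds for the whole system, and
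\begin{equation}\label{eq:hardyalpha}
E_\alpha[\psi]\geqslant\int\Big(\frac1{R^2}-\frac{K|\alpha|}R-K\alpha^2\Big)|\psi|^2,\qquad\psi\in\cF.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi\in\cF^\circ$ be supported in a small ball about $p\neq0$ and antisymmetric within the clusters. By \eqref{eq:local} and Fubini's theorem, $E_\alpha[\psi]$ is the sum of $\|\nabla_Z\psi\|^2$ and of the energy forms of the clusters, integrated over the remaining variables. Hence $E_\alpha[\psi]\geqslant-K\alpha^2\|\psi\|^2$.

Choose orbit sums $F_l$ with $\sum F_l^2>0$ on $\{1\leqslant R\leqslant2\}$, and apply Lemma \ref{lem:form}(iii) to the functions $F_l/(\sum F_l^2)^{1/2}$. This gives $E_\alpha\geqslant-K(1+\alpha^2)$ on the functions of $\cF$ supported in that annulus. Inserting $\varphi(R)\Phi$ with a fixed $\varphi$, we get $e+tq\geqslant-K(1+t^2)$ for all real $t$. In particular $e_0>-\infty$.

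For $|t|\leqslant1$ write $e+tq=(1-|t|)e+|t|(e\pm q)$. Together with the previous bound this yields $e+tq\geqslant e_0-K(|t|+t^2)$ for all $t$. By \eqref{eq:polar},
\begin{equation}\label{eq:withradial}
E_\alpha[\psi]\geqslant\|\partial_R\psi\|^2+\int\Big(\frac{e_0}{R^2}-\frac{K|\alpha|}R-K\alpha^2\Big)|\psi|^2.
\end{equation}
If $\kappa\geqslant1$, the radial Hardy inequality gives \eqref{eq:hardyalpha}. It follows that $E_\alpha[\psi]\geqslant\frac12\|\psi/R\|^2-K\alpha^2\|\psi\|^2$. Combining this with \eqref{eq:withradial} proves \eqref{eq:SR}.
\end{proof}

\begin{lemma}\label{lem:reg}
Fix $\alpha$. Suppose that every proper subsystem satisfies \eqref{eq:SR} and has an essentially self-adjoint $\dot H_\alpha$. Let $F$ be the orbit sum of a bump $f$ at $p\neq0$. Then multiplication by $F$ maps the domain of $\dot H_\alpha^*$ into the domain of the closure of $\dot H_\alpha$.
\end{lemma}

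\begin{proof}
Define $\cH_p$ and $\cD_p$ like $\cH$ and $\cD_\alpha$, keeping only the pairs and permutations inside the clusters of $p$. The operator $-\Delta$ is symmetric on $\cD_p$. This domain contains the algebraic tensor product of $C_0^\infty(Z)$ with the domains $\cD_\alpha$ of the clusters, on which $-\Delta$ is essentially self-adjoint and bounded below. Let $H_p$ be the closure and $\cV$ its form domain.

Multiplication by $f=\varphi(|\cdot-p|^2)$ preserves $\cD_p$, and
\[
T_f:=[H_p,f]=-4\varphi'\Big((z-p)\cdot\nabla_z+\sum_CR_C\partial_{R_C}\Big)-\Delta f,\qquad z\in Z.
\]
By \eqref{eq:SR}, $T_f$ extends to a bounded map $\cV\to\cH_p$. It is skew-symmetric.

Let $\psi$ be in the domain of $\dot H_\alpha^*$ and let $u\in\cD_p$. The antisymmetrisation of $fu$ lies in $\cD_\alpha$, so
\[
\langle f\psi,H_pu\rangle=\langle f\dot H_\alpha^*\psi,u\rangle-\langle\psi,T_fu\rangle.
\]
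The right side is continuous in the $\cV$-norm of $u$, and $\cD_p$ is a core for $H_p$. Hence $f\psi\in\cV$. The same holds for a bump $\tilde f$ equal to one near $\operatorname{supp}f$. Then $\langle\psi,T_fu\rangle=-\langle T_f(\tilde f\psi),u\rangle$ is continuous in the $L^2$-norm of $u$, so $f\psi$ lies in the domain of $H_p$.

Take $u_k\in\cD_p$ converging to $f\psi$ in graph norm. Since $T_{\tilde f}$ is bounded on $\cV$, also $\tilde fu_k\to f\psi$ in graph norm. The antisymmetrisations of $\tilde fu_k$ belong to $\cD_\alpha$ and converge in graph norm to a non-zero multiple of $F\psi$.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:crit}
Let $N,M\geqslant1$ and $m>0$. The following are equivalent.
\begin{itemize}
\item[(a)] $\dot H_\alpha$ is essentially self-adjoint for every $\alpha\in\R$.
\item[(b)] $\dot H_0$ is essentially self-adjoint.
\item[(c)] $\kappa_{N',M'}(m)\geqslant1$ for every subsystem with $N'+M'\geqslant3$.
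\end{itemize}
In that case every $\dot H_\alpha$ is bounded below.
\end{theorem}

\begin{proof}
(c)$\Rightarrow$(a). We prove (a) and \eqref{eq:SR} by induction on $n$. For $n=2$, $\dot H_\alpha$ is a symmetric extension of $-\Delta|_{C_0^\infty(\R^3\setminus\{0\})}$, whose deficiency indices are $(1,1)$. Its domain is not contained in $H^2$, so it is essentially self-adjoint.

Let $n\geqslant3$. Lemma \ref{lem:lower} gives \eqref{eq:SR} and \eqref{eq:hardyalpha}. Set $\rho(R):=R/(1+aR)$ with $a=1+K|\alpha|$. Since $(\rho'/\rho)^2\leqslant R^{-2}-2a/R+3a^2$, there is $\lambda$ such that
\begin{equation}\label{eq:agmon}
E_\alpha+\lambda\geqslant1+(\rho'/\rho)^2\qquad\text{on }\cF.
\end{equation}
It suffices to show that $(\dot H_\alpha^*+\lambda)\psi=0$ implies $\psi=0$.

Let $f(R)$ be real, Lipschitz, and compactly supported in $(0,\infty)$. Choose finitely many orbit sums $F_l$ such that $G:=1-\prod_l(1-F_l)$ equals one near $\operatorname{supp}f$. By Lemma \ref{lem:reg}, $G\psi$ is the limit in graph norm of functions $\psi_k\in\cD_\alpha$. The adjoint acts as $-\Delta$ away from the hyperplanes, so $(\dot H_\alpha+\lambda)\psi_k\to0$ in $L^2(\operatorname{supp}f)$. Apply \eqref{eq:agmon} to $f\psi_k$, use Lemma \ref{lem:form}(ii) and (iii), and let $k\to\infty$. The result is
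\[
\|f\psi\|^2\leqslant\int\big(f'^2-f^2\rho'^2/\rho^2\big)|\psi|^2.
\]
Since $\rho$ and $\rho'$ are bounded, a cut-off at infinity extends this to $f=(\rho-\varepsilon)_+$. For this choice the right side equals
\[
\int_{\{\rho>\varepsilon\}}\rho'^2\big(1-(1-\varepsilon/\rho)^2\big)|\psi|^2,
\]
which tends to zero with $\varepsilon$ by dominated convergence. Thus $\psi=0$.

(a)$\Rightarrow$(b) is trivial.

(b)$\Rightarrow$(c). Suppose that (c) fails, and consider first a minimal subsystem with $\kappa<1$. Its proper subsystems satisfy \eqref{eq:SR}, so $\kappa>-\infty$ by Lemma \ref{lem:lower}. Let $\Lambda_F$ be the Friedrichs extension of its operator $\Lambda$. Fix $\kappa'\in(\kappa,1)$ and a unit vector $\Phi$ in the spectral subspace of $\Lambda_F$ for $[\kappa,\kappa']$. In this subspace solve
\[
U''=\Lambda_FU,\qquad U(0)=\Phi,\qquad U'(0)=\mathrm i\Phi.
\]
Then $\|U(t)\|\leqslant Ke^{s|t|}$ for some $s<1$, and $\im\langle U,U'\rangle\equiv1$.

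Let $\eta(t)$ be real and smooth, equal to one near $-\infty$ and to zero near $+\infty$. Put $\psi:=R^{1-d/2}(\eta U)(\ln R)$. This function is square-integrable because $s<1$. Integration by parts in $t=\ln R$ against elements of $\cD_0$ shows that $\psi$ is in the domain of $\dot H_0^*$, with
\[
\dot H_0^*\psi=R^{-1-d/2}(-\eta''U-2\eta'U'),\qquad
\im\langle\psi,\dot H_0^*\psi\rangle=-\int2\eta\eta'\,\ud t=1.
\]
So the adjoint of the subsystem is not symmetric.

If the subsystem is proper, let $p$ be a configuration of the whole system in which the particles of the subsystem coincide and there are no other coincidences. Choose $\eta$ and a real $0\neq\zeta\in C_0^\infty(Z)$ so that $\zeta\otimes\psi$ is supported in a small ball about $p$. By Fubini's theorem, the antisymmetrisation of $\zeta\otimes\psi$ lies in the domain of the adjoint of the whole system. It is mapped to the antisymmetrisation of $(-\Delta\zeta)\otimes\psi+\zeta\otimes\dot H_0^*\psi$. The distinct permuted balls are disjoint, so the expectation of the adjoint in this vector is again not real. Hence (b) fails.
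\end{proof}

\section{The Hardy constants at equal masses}\label{sec:equal}

Throughout this section $m=1$.

\subsection{Three particles}

\begin{proposition}\label{prop:three}
One has $\kappa_{2,1}(1)=\kappa_{1,2}(1)\geqslant9/4$.
\end{proposition}

\begin{proof}
Use $r=(x_1-y)/\sqrt2$ and $\varrho=\sqrt{2/3}\,\big(x_2-\frac12(x_1+y)\big)$, with $|r|=\sin\theta$ and $|\varrho|=\cos\theta$ on $S$. Let $P$ be the exchange of $x_1$ and $x_2$, and let $s=3/2$. Here $\Lambda=-\Delta_S+4$.

The projections onto total angular momentum $\ell$ are averages over rotations. They preserve $\cD_S$ and commute with $\Lambda$. We may therefore assume that $\Phi\in\cD_S$ satisfies $\Phi=Y(\hat\varrho)/|r|+O(|r|)$, where $Y$ is a spherical harmonic of degree $\ell$, possibly zero.

Let $f_\ell$ solve
\[
-f_\ell''+\frac{\ell(\ell+1)}{\cos^2\theta}f_\ell=s^2f_\ell,\qquad f_\ell(0)=1,\qquad f_\ell(\pi/2)=0.
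\]
The lowest Dirichlet eigenvalue of the operator on the left is $(\ell+2)^2>s^2$. Hence $f_\ell$ exists, and the maximum principle gives $0\leqslant f_\ell\leqslant f_1$ for $\ell\geqslant1$. The function
\[
\Psi:=(1-P)\,\frac{Y(\hat\varrho)f_\ell(\theta)}{\sin\theta\cos\theta}
\]
solves $(\Lambda-s^2)\Psi=0$ away from the hyperplanes. The exchange sends a point with $r=0$ to a point with $\theta=\pi/3$ and opposite $\hat\varrho$. Therefore
\[
\Psi=Y\big(|r|^{-1}-\gamma_\ell\big)+O(|r|),\qquad
\gamma_\ell:=-f_\ell'(0)+(-1)^\ell\tfrac4{\sqrt3}f_\ell(\pi/3).
\]
The difference $\Phi-\Psi$ is Lipschitz on $S$ and equals $\gamma_\ell Y$ at $r=0$. Green's formula at the two hyperplanes gives
\[
\langle\Phi,(\Lambda-s^2)\Phi\rangle=\|\nabla_S(\Phi-\Psi)\|^2+(4-s^2)\|\Phi-\Psi\|^2+8\pi\gamma_\ell\|Y\|_{L^2(\mathbb S^2)}^2.
\]

With $\phi=\pi/2-\theta$ one has $f_0\propto\sin s\phi$ and $f_1\propto s\cos s\phi-\cot\phi\,\sin s\phi$. This gives
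\[
\gamma_0=\tfrac4{\sqrt3}-\tfrac32>0,\qquad
\gamma_1=\tfrac56-\tfrac4{\sqrt3}\big(\tfrac2{\sqrt3}-1\big)=\tfrac4{\sqrt3}-\tfrac{11}6>0.
\]
Finally, $0\leqslant f_\ell\leqslant f_1$ and $f_\ell(0)=f_1(0)$ imply $\gamma_\ell\geqslant\gamma_1$ for $\ell\geqslant1$.
\end{proof}

\subsection{Four or more particles}

We shall bound the energy in a harmonic trap by $n/2$ times the energy of one trapped pair. The algebraic step is the next lemma. In \cite{Goto} the comparison matrix $\varphi$ is the free lattice resolvent. Here it is built from the interacting two-body problem, which avoids any loss in a trap.

\begin{lemma}\label{lem:srp}
Let $k$ be a real symmetric $L\times L$ matrix. Let $u_z\in\R^L$ satisfy $\int|u_z|^4\ud z<\infty$, and put $V:=\int|u_z\otimes u_z\rangle\langle u_z\otimes u_z|\,\ud z$. If $k\otimes1+1\otimes k-V\geqslant0$, then for all $N$ and $M$
\[
\sum_ik_{x_i}+\sum_jk_{y_j}-\sum_{i,j}V_{x_iy_j}\geqslant0\qquad\text{on }\textstyle\bigwedge^N\mathbb C^L\otimes\bigwedge^M\mathbb C^L.
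\]
\end{lemma}

\begin{proof}
The operator is real, so it suffices to consider real states. We view them as matrices $W:\bigwedge^M\R^L\to\bigwedge^N\R^L$. Let $T$ be the second quantisation of $k$, and let $n_z=c^*(u_z)c(u_z)$, where $c$ is the fermionic annihilation operator. The Hamiltonian acts as
\[
\cL(W)=TW+WT-\int n_zWn_z\,\ud z.
\]

Let $A=(WW^{\mathsf T})^{1/2}$ and $B=(W^{\mathsf T}W)^{1/2}$. For a singular value decomposition $W=\sum_as_a|\phi_a\rangle\langle\phi_a'|$ we have
\[
\tr(W^{\mathsf T}n_zWn_z)=\sum_{a,b}s_as_b\langle\phi_a,n_z\phi_b\rangle\langle\phi'_a,n_z\phi'_b\rangle
\leqslant\tfrac12\tr(An_zAn_z)+\tfrac12\tr(Bn_zBn_z).
\]
So the energy of $W$ is at least the mean of the energies of $A$ and $B$. This reduces the claim to $N=M$. It also shows that, in that case, the lowest eigenvalue $\lambda_N$ of $\cL$ has an eigenmatrix $W\geqslant0$.

Let $\cL_1\geqslant0$ be the map $\cL$ for $N=M=1$. For $\varepsilon>0$ let $\varphi:=(\cL_1+\varepsilon)^{-1}(\mathbf 1)$. The Dyson series gives $e^{-t\cL_1}(\mathbf 1)\geqslant e^{-2tk}$ as matrices, so $\varphi$ is positive definite. Moreover
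\begin{equation}\label{eq:super}
k\varphi+\varphi k-\int\langle u_z,\varphi u_z\rangle\,|u_z\rangle\langle u_z|\,\ud z=\mathbf 1-\varepsilon\varphi\geqslant-\varepsilon\varphi.
\end{equation}
Put $G_N:=\bigwedge^N\varphi>0$ and $D(O):=\frac{\ud}{\ud t}\bigwedge^N(\varphi+tO)\big|_{t=0}$. Then
\[
D(|u\rangle\langle u|)=c^*(u)G_{N-1}c(u),\qquad D(\varphi)=NG_N,\qquad D(k\varphi+\varphi k)=TG_N+G_NT.
\]
The first identity shows that $D$ preserves positivity. The anticommutation relations give, with $G_{-1}=0$,
\[
c(u)G_Nc^*(u)=\langle u,\varphi u\rangle G_{N-1}-c^*(\varphi u)G_{N-2}c(\varphi u)\leqslant\langle u,\varphi u\rangle G_{N-1}.
\]
Hence $n_zG_Nn_z\leqslant\langle u_z,\varphi u_z\rangle D(|u_z\rangle\langle u_z|)$. Applying $D$ to \eqref{eq:super}, we obtain $\cL(G_N)\geqslant-\varepsilon NG_N$. Therefore
\[
\lambda_N\tr(WG_N)=\tr\big(W\cL(G_N)\big)\geqslant-\varepsilon N\tr(WG_N).
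\]
Since $\tr(WG_N)>0$ and $\varepsilon$ is arbitrary, $\lambda_N\geqslant0$.
\end{proof}

We now restore the centre of mass. We write $\widetilde\cD_0$ and $\widetilde\cF$ for the spaces defined like $\cD_0$ and $\cF$ with $\R^{3n}$ in place of $X$. Lemma \ref{lem:form} holds for them unchanged.

\begin{proposition}\label{prop:trap}
For every $\psi\in\widetilde\cD_0$,
\begin{equation}\label{eq:trap}
E[\psi]+\int\Big(\sum_i|x_i|^2+\sum_j|y_j|^2\Big)|\psi|^2\geqslant2n\|\psi\|^2.
\end{equation}
Consequently $\kappa_{N,M}(1)\geqslant(N+M-\frac52)^2$ whenever $N+M\geqslant3$.
\end{proposition}

\begin{proof}
Let $h=-\Delta+|x|^2$ on $\R^3$ and $k=h-2$. For one pair put $z=(x+y)/\sqrt2$ and $r=(x-y)/\sqrt2$, so that $k_x+k_y=(h_z-3)+(h_r-1)$. By Mehler's formula,
\[
v_t(r):=\big(e^{-t(h-1)}\delta_0\big)(r)=e^t(2\pi\sinh2t)^{-3/2}e^{-\frac12|r|^2\coth2t}.
\]
For $\varepsilon>0$ define $g$ by
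\[
g^{-1}:=\langle v_\varepsilon,(h-1)^{-1}v_\varepsilon\rangle=\int_{2\varepsilon}^\infty v_t(0)\,\ud t
=\frac1{2\pi^{3/2}\sqrt{e^{8\varepsilon}-1}}=\frac{1+O(\varepsilon)}{(2\pi)^{3/2}\sqrt{4\varepsilon}}.
\]
Let $u_z:=g^{1/4}e^{-\varepsilon k}\delta_{z/\sqrt2}$. The corresponding pair potential is the bounded operator
\[
V=g\,e^{-2\varepsilon(h_z-3)}\otimes|v_\varepsilon\rangle\langle v_\varepsilon|.
\]
Since $h_z\geqslant3$ and $g|v_\varepsilon\rangle\langle v_\varepsilon|\leqslant h_r-1$, we have $k_x+k_y-V\geqslant0$. Apply Lemma \ref{lem:srp} to the compressions onto the span of the first $L$ Hermite functions and let $L\to\infty$. With $\mathsf H$ the sum of $k$ over all particles, this gives
\begin{equation}\label{eq:regpos}
\mathsf H-\sum_\sigma V_\sigma\geqslant0.
\end{equation}

We test \eqref{eq:regpos} on $e^{-\varepsilon\mathsf H}\psi$. By \eqref{eq:TMS}, in the sense of distributions
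\[
\mathsf H\psi=\psi'+4\pi\sum_\sigma\xi_\sigma\delta(r_\sigma),
\]
where $\psi'\in L^2$ and $\langle\psi,\psi'\rangle$ is the difference of the two sides of \eqref{eq:trap}. Let $\mathsf H_\sigma\geqslant0$ be the sum of $k$ over the particles outside $\sigma$, and let
\[
F_\sigma:=e^{-2\varepsilon(h_z-3)}\int v_{2\varepsilon}(r_\sigma)\,\psi\,\ud r_\sigma.
\]
Then \eqref{eq:regpos} reads
\begin{equation}\label{eq:tested}
0\leqslant\langle e^{-2\varepsilon\mathsf H}\psi,\psi'\rangle
+\sum_\sigma\big\langle e^{-2\varepsilon\mathsf H_\sigma}gF_\sigma,\;4\pi g^{-1}\xi_\sigma-F_\sigma\big\rangle.
\end{equation}

The formula for $v_t$ gives $\int v_{2\varepsilon}|r|^{-1}\ud r=4\pi g^{-1}+O(\sqrt\varepsilon)$. The remainder in \eqref{eq:TMS} contributes $O(\sqrt\varepsilon)$ to $F_\sigma$. Moreover $h_z\xi_\sigma\in L^2$, because the other singular factors in \eqref{eq:core} do not involve the pair $\sigma$. Hence
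\[
F_\sigma=4\pi g^{-1}\xi_\sigma+O(\sqrt\varepsilon)\qquad\text{in }L^2.
\]
The sum in \eqref{eq:tested} thus tends to zero with $\varepsilon$, and \eqref{eq:trap} follows.

Finally, let $\Phi\in\cD_S$ be normalised, and let $s>0$ satisfy $\langle\Phi,\Lambda\Phi\rangle\leqslant s^2$. Insert in \eqref{eq:trap} the product of $R^{1-d/2}\varphi(R)\Phi$ and a function of the centre of mass. The infimum over the latter contributes $3$. The infimum over $\varphi\in C_0^\infty(0,\infty)$ contributes at most $2s+2$, the ground state energy of $-\partial_R^2-R^{-1}\partial_R+s^2R^{-2}+R^2$ in $L^2(R\,\ud R)$. Thus $2s+5\geqslant2n$.
\end{proof}

Propositions \ref{prop:three} and \ref{prop:trap} show that
\begin{equation}\label{eq:94}
\kappa_{N,M}(1)\geqslant\tfrac94\qquad\text{whenever }N+M\geqslant3.
\end{equation}
By Theorem \ref{thm:crit}, this already proves essential self-adjointness at equal masses.

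\section{Nearly equal masses}\label{sec:near}

The space $\widetilde\cF$ does not depend on $m$. We use Lebesgue measure on $\R^{3n}$ for all $m$, which multiplies all forms by a common constant. By \eqref{eq:local}, the energy at mass $m$ is then $E_x+m^{-1}E_y$, where
\[
E_x[w_\fm\chi]=\sum_i\int w_\fm^2|\nabla_{x_i}\chi|^2,\qquad E_y[w_\fm\chi]=\sum_j\int w_\fm^2|\nabla_{y_j}\chi|^2.
\]
The forms $E_x$ and $E_y$ do not depend on $m$. They need not be positive on the whole of $\widetilde\cF$. In this section $E=E_x+E_y$ is the energy at $m=1$, and $\lesssim$ hides only absolute constants.

\begin{proposition}\label{prop:compare}
There is an absolute constant $K_0$ such that $|E_x[\psi]-E_y[\psi]|\leqslant K_0E[\psi]$ for all $N$, $M$ and $\psi\in\widetilde\cF$.
\end{proposition}

\begin{proof}
By Appendix \ref{app:dense} we may take $\psi\in\widetilde\cD_0$, with $m=1$. Let $a(\cdot)$ and $b(\cdot)$ be the annihilation operators of the two species. They act on the two factors of a tensor product of Fock spaces, so they commute with each other.

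Let $u=u_{t,z}:=e^{t\Delta}\delta_z$. Below, $\nabla$ and $\Delta$ refer to $z$, and $\dot u=\partial_tu=\Delta u$. By the Pauli principle,
\begin{equation}\label{eq:pauli}
\|a(\nabla^lu)\|,\ \|b(\nabla^lu)\|\lesssim t^{-3/4-l/2}\quad(l=0,1,2),\qquad\|u\|^2=(8\pi t)^{-3/2}.
\end{equation}
We write $\|\cdot\|$ for the norm in $L^2(\ud z)$ of Fock-space valued functions, and $\|\cdot\|_*$ for the norm in $L^2(\ud t\,\ud z)$.

Define the charge $\xi$ by
\[
\sqrt{NM}\,\psi(x,\cdot\,;y,\cdot)=\frac{\xi(\frac{x+y}2)}{4\pi|x-y|}+O(|x-y|).
\]
It is a smooth, compactly supported function with values in Fock space. Put $\Xi:=\||\nabla|^{1/2}\xi\|$ and
\[
F:=b(u)a(u)\psi,\qquad Z:=b(\nabla u)a(u)\psi-b(u)a(\nabla u)\psi,\qquad
\Theta:=\nabla\cdot Z=b(\dot u)a(u)\psi-b(u)a(\dot u)\psi.
\]
Let $G_\varepsilon:=\int_{2\varepsilon}^\infty(4\pi t)^{-3/2}\ud t$. The expansion of $\psi$ gives, in $L^2(\ud z)$ as $\varepsilon\to0$,
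\begin{equation}\label{eq:FZ}
F(\varepsilon)=G_\varepsilon\xi+O(\sqrt\varepsilon),\qquad Z(\varepsilon)=O(1).
\end{equation}
The leading term of $\psi$ does not contribute to $Z$ because it is even in $x-y$. We also use the relation, proved in Appendix \ref{app:tan},
\begin{equation}\label{eq:tan}
2\int_\varepsilon^\infty\|a(\dot u)\psi\|^2\ud t=\sum_i\|\nabla_{x_i}e^{\varepsilon\Delta_{x_i}}\psi\|^2=E_x+G_\varepsilon\|\xi\|^2+o(1),
\end{equation}
and its analogue for the other species.

\emph{Step 1: the energy as a sum of squares.} Define
\[
A:=a(\dot u)\psi+b^*(u)\xi,\quad A':=b(u)\xi,\qquad B:=b(\dot u)\psi+a^*(u)\xi,\quad B':=a(u)\xi.
\]
The anticommutation relations and the identity $2b(u)a(\dot u)\psi=\partial_tF-\Theta$ give
\[
\|A\|^2+\|A'\|^2=\|a(\dot u)\psi\|^2+\re\langle\partial_tF-\Theta,\xi\rangle+\|u\|^2\|\xi\|^2.
\]
Integrate over $t>\varepsilon$. By \eqref{eq:FZ} and \eqref{eq:tan} the terms containing $G_\varepsilon$ cancel. With $J_\varepsilon:=2\re\int_\varepsilon^\infty\langle\Theta,\xi\rangle\,\ud t$ we obtain, for the two species,
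\[
2\int_\varepsilon^\infty\!\big(\|A\|^2+\|A'\|^2\big)\ud t=E_x-J_\varepsilon+o(1),\qquad
2\int_\varepsilon^\infty\!\big(\|B\|^2+\|B'\|^2\big)\ud t=E_y+J_\varepsilon+o(1).
\]
Adding the two identities shows that the integrals converge as $\varepsilon\to0$. Hence $J:=\lim J_\varepsilon$ exists, and
\begin{equation}\label{eq:sos}
E=2\big(\|A\|_*^2+\|A'\|_*^2+\|B\|_*^2+\|B'\|_*^2\big),\qquad|E_x-E_y|\leqslant E+2|J|.
\end{equation}
Furthermore $\Theta=a(u)B-b(u)A+a^*(u)B'-b^*(u)A'$. By \eqref{eq:pauli},
\begin{equation}\label{eq:Theta}
\|t^{3/4}\Theta\|_*\lesssim\sqrt E.
\end{equation}

\emph{Step 2: an auxiliary estimate.} Let $j(t,z)$ be operator-valued, with $\|j\|+\sqrt t\,\|\nabla j\|\lesssim t^{-1}$ in operator norm. For every $L\geqslant1$ and every first derivative $\partial$ in $z$,
\begin{equation}\label{eq:aux}
\int_0^\infty|\langle j\,\partial\xi,\eta\rangle|\,\ud t\lesssim\Xi\,\big(L^{1/2}\|t^{-3/4}\eta\|_*+L^{-1/2}\|t^{-1/4}\nabla\eta\|_*\big).
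\end{equation}
To see this, split $\xi=\xi_<+\xi_>$ at the frequency $L/\sqrt t$. By Plancherel's theorem, $\|t^{-1/4}\nabla\xi_<\|_*^2=2L\Xi^2$ and $\|t^{-3/4}\xi_>\|_*^2=2\Xi^2/L$. Integrate by parts in the term with $\xi_>$, and apply the Cauchy--Schwarz inequality to both terms.

\emph{Step 3: the bound $\Xi^2\lesssim E$.} Let $\gamma:=b+b^*$, so that $\gamma(u)^2=\|u\|^2$. We have $A+A'=a(\dot u)\psi+\gamma(u)\xi$, and $a(\dot u)\psi$ solves the heat equation. Hence
\[
(\partial_t-\Delta)(A+A')=-\gamma(u)\Delta\xi-2\gamma(\nabla u)\cdot\nabla\xi.
\]
Fix a non-zero $\omega\geqslant0$ in $C_0^\infty(1,2)$, and let $\eta:=\omega(\sqrt t\,|\nabla|/L)\xi$. Pair the last identity with $t\gamma(u)\eta$ in $L^2(\ud t\,\ud z)$.

The first term on the right gives $cL\Xi^2$, with $c=2(8\pi)^{-3/2}\int\omega>0$. The second is $O(\Xi^2)$ uniformly in $L$, by \eqref{eq:aux} with $j=t\gamma(u)\gamma(\nabla u)$. On the left we integrate by parts and use
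\[
\|(\partial_t+\Delta)(t\gamma(u)\eta)\|_*+\|\gamma(u)\eta\|_*\leqslant K_L\Xi,
\]
which follows from \eqref{eq:pauli} with $K_L$ depending only on $L$. There are no boundary terms. Indeed, for cut-offs $\vartheta(t)$ with $t\vartheta'$ uniformly bounded and supported ever closer to $0$ and $\infty$, the additional term $\int t\vartheta'\langle A+A',\gamma(u)\eta\rangle\,\ud t$ tends to zero by dominated convergence.

By \eqref{eq:sos} we conclude that $L\Xi^2\lesssim\Xi^2+K_L\sqrt E\,\Xi$. Choosing $L$ to be a large absolute constant gives $\Xi^2\lesssim E$.

\emph{Step 4: the bound $|J|\lesssim E$.} Write $\xi=\xi'+\partial_t(te^{t\Delta}\xi)$. The Fourier multiplier that maps $\xi$ to $\xi'$ is $O(\min(1,t|p|^2))$, so $\|t^{-3/4}\xi'\|_*\lesssim\Xi$. By \eqref{eq:Theta}, $\xi'$ contributes $O(\sqrt E\,\Xi)$ to $J$.

For the other part put $\zeta:=t\nabla e^{t\Delta}\xi$. Then $\|t^{-5/4}\zeta\|_*+\|t^{-3/4}\nabla\zeta\|_*\lesssim\Xi$, and
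\[
\int_0^\infty\langle\Theta,\partial_t(te^{t\Delta}\xi)\rangle\,\ud t=\int_0^\infty\langle\partial_tZ,\zeta\rangle\,\ud t.
\]
The boundary terms vanish at $t=0$ by \eqref{eq:FZ}, and at $t=\infty$ because $\|Z\|=O(t^{-5/4})$ and $\|\zeta\|=O(t^{1/2})$. Direct differentiation and $\langle\nabla u,u\rangle=0$ give
\begin{align*}
\partial_tZ&=\nabla\Theta+2b(\nabla u)a(\dot u)\psi-2a(\nabla u)b(\dot u)\psi,\\
b(\nabla u)a(\dot u)\psi&=b(\nabla u)A+b^*(u)\nabla A'-b^*(u)b(u)\nabla\xi,
\end{align*}
and the analogue of the second line with the species interchanged.

Pair each term with $\zeta$, and integrate by parts in $\nabla\Theta$ and $\nabla A'$. By \eqref{eq:pauli}, \eqref{eq:sos} and \eqref{eq:Theta}, the terms containing $\Theta$, $A$ and $A'$ are $O(\sqrt E\,\Xi)$. The last term is $O(\Xi^2)$, by \eqref{eq:aux} with $L=1$, $j=\sqrt t\,b^*(u)b(u)$ and $\eta=\zeta/\sqrt t$. The other species is treated in the same way.

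Thus $|J|\lesssim\sqrt E\,\Xi+\Xi^2\lesssim E$ by Step 3, and \eqref{eq:sos} completes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. If $|m-1|\leqslant\delta$, then $\dot H_\alpha$ is essentially self-adjoint and bounded below for all $N,M\geqslant1$ and all $\alpha\in\R$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:compare}, $|E_y|\leqslant K_1E$ with $K_1=(1+K_0)/2$. Hence
\[
E_x+m^{-1}E_y\geqslant\big(1-K_1|m^{-1}-1|\big)E\qquad\text{on }\widetilde\cF.
\]
Take $m$ so close to one that the factor is positive, and let $n\geqslant3$. The hyperradius at mass $m$ satisfies
\[
R_m^2=\min_{c\in\R^3}\Big(\sum_i|x_i-c|^2+m\sum_j|y_j-c|^2\Big)\geqslant\min(1,m)R_1^2.
\]
By \eqref{eq:94}, applied at fixed centre of mass, $E\geqslant\frac94R_1^{-2}$ on $\widetilde\cF$.

Apply these inequalities to the product of an element of $\cF$ and a function of the centre of mass whose kinetic energy tends to zero. The result is
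\[
\kappa_{N,M}(m)\geqslant\tfrac94\min(1,m)\big(1-K_1|m^{-1}-1|\big).
\]
The right side does not depend on $N$ or $M$, and it exceeds one in a neighbourhood of $m=1$. Theorem \ref{thm:crit} gives the conclusion.
\end{proof}

\section{Applications and concluding remarks}\label{sec:end}

For $|m-1|\leqslant\delta$, Theorems \ref{thm:bare} and \ref{thm:main} answer the question of \cite{MO} for all particle numbers. The TMS condition at simple collisions is a condition of self-adjointness exactly when one of the species consists of a single particle. In all other cases it becomes one once disjoint pairs are required to behave independently, as in \eqref{eq:core}.

No assumption on the regularity of the charges, on semi-boundedness, or on the behaviour at triple collisions is needed to single out the Hamiltonian. Every self-adjoint operator that extends $\dot H_\alpha$ is its closure. In particular, for the spin-$\frac12$ Fermi gas the scattering length determines the dynamics, and there is no analogue, for any number of particles, of the three-body parameter of \cite{MF,C15}.

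We have not determined the optimal range of masses, and we have not computed $\delta$. The three-body results of \cite{C15,MO2} suggest that, for $N,M\geqslant2$, the best range one can hope for is $m^{**}\leqslant m\leqslant1/m^{**}$. Theorem \ref{thm:crit} reduces this question to the inequalities $\kappa_{N,M}(m)\geqslant1$, which we have proved only near $m=1$. Also, when one of these inequalities fails, we have shown non-uniqueness only at $\alpha=0$.

\appendix

\section{Proof of Lemma \ref{lem:form}(iv)}\label{app:dense}

We approximate each summand $w_\fm\chi$ of $\psi$ in three steps. First we mollify $\chi$. Then we compose it with the map that sends $r_\sigma$ to $(1-\varepsilon/|r_\sigma|)_+r_\sigma$ for each $\sigma\in\fm$ and fixes the orthogonal variables. Last, we mollify again on a scale much smaller than $\varepsilon$.

The resulting function is smooth, supported in a fixed compact subset of $X_\fm$, and independent of $r_\sigma$ near $\Gamma_\sigma$. It is therefore allowed in \eqref{eq:core}. In each step the functions converge uniformly, and their gradients stay bounded and converge almost everywhere. Since $w_\fm^2$ is locally integrable, a fixed partition of unity, formula \eqref{eq:local} and dominated convergence give the convergence of $E$. The same argument applies to $E_x$ and $E_y$. Antisymmetrisation produces a finite sum of approximations of the same kind, so it preserves the convergence.

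\section{Proof of the identity \eqref{eq:tan}}\label{app:tan}

The first equality is $2\int_\varepsilon^\infty|p|^4e^{-2t|p|^2}\ud t=|p|^2e^{-2\varepsilon|p|^2}$ in Fourier space.

For the second, split $\psi$ by a fine smooth partition of unity. Two pieces with disjoint supports contribute $o(1)$, by the Gaussian decay of the heat kernel. By polarisation we may thus assume that $\psi$ is $w_\fm$ times a function in $C_0^\infty(X_\fm)$. If the particle $i$ is unmatched, its term converges to $\|\nabla_{x_i}\psi\|^2$.

If $(i,j)\in\fm$, put $s=x_i-y_j$ and write $\psi=\chi(s)/|s|$. Here $\chi$ is smooth and compactly supported, with values in the $L^2$-space of all variables other than $x_i$. We must show that
\[
\|\nabla_se^{\varepsilon\Delta_s}\psi\|^2=\int\frac{\|\nabla\chi\|^2}{|s|^2}\,\ud s+16\pi^2G_\varepsilon\|\chi(0)\|^2+o(1).
\]
Both sides are additive under the splitting of $\chi$ into its even and odd parts, so we may assume that $\chi$ is even or odd.

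We have $-\Delta_s\psi=4\pi\chi(0)\delta+f$, with $f=-|s|\,\nabla\cdot(|s|^{-2}\nabla\chi)\in L^1$. The left side equals
\[
4\pi\big\langle(e^{2\varepsilon\Delta_s}\psi)(0),\chi(0)\big\rangle+\int\langle e^{2\varepsilon\Delta_s}\psi,f\rangle\,\ud s,
\]
and $(e^{2\varepsilon\Delta_s}\psi)(0)=4\pi G_\varepsilon\chi(0)+O(\sqrt\varepsilon)$. If $\chi$ is even, then $f\in L^2$. If $\chi$ is odd, then $\psi$ is bounded. In both cases the integral converges to $\int\langle\psi,f\rangle\,\ud s$. Integration by parts turns this into $\int\|\nabla\chi\|^2|s|^{-2}\ud s$, with no boundary term because $\chi(0)=0$ or $\nabla\chi(0)=0$. Summing over $i$ gives \eqref{eq:tan}.

\begin{thebibliography}{99}

\bibitem{BP} H.~Bethe and R.~Peierls, Quantum theory of the diplon, \emph{Proc. R. Soc. Lond. A} \textbf{148} (1935), 146--156.

\bibitem{Blume} D.~Blume, Few-body physics with ultracold atomic and molecular systems in traps, \emph{Rep. Prog. Phys.} \textbf{75} (2012), 046401; arXiv:1111.0941.

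\bibitem{C12} M.~Correggi, G.~Dell'Antonio, D.~Finco, A.~Michelangeli and A.~Teta, Stability for a system of $N$ fermions plus a different particle with zero-range interactions, \emph{Rev. Math. Phys.} \textbf{24} (2012), 1250017.

\bibitem{C15} M.~Correggi, G.~Dell'Antonio, D.~Finco, A.~Michelangeli and A.~Teta, A class of Hamiltonians for a three-particle fermionic system at unitarity, \emph{Math. Phys. Anal. Geom.} \textbf{18} (2015); arXiv:1505.04132.

\bibitem{Ef} V.~Efimov, Energy levels of three resonantly interacting particles, \emph{Nucl. Phys. A} \textbf{210} (1973), 157--188.

\bibitem{FT} D.~Finco and A.~Teta, Remarks on the Hamiltonian for the fermionic unitary gas model, \emph{Rep. Math. Phys.} \textbf{69} (2012), 131--159.

\bibitem{Goto} Y.~Goto, Stability and thermodynamic limit of $N+M$ fermion systems with point interactions, arXiv:2612.22150.

\bibitem{Lieb} E.~H.~Lieb, Two theorems on the Hubbard model, \emph{Phys. Rev. Lett.} \textbf{62} (1989), 1201--1204.

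\bibitem{MO} A.~Michelangeli and A.~Ottolini, On point interactions realised as Ter-Martirosyan--Skornyakov Hamiltonians, \emph{Rep. Math. Phys.} \textbf{79} (2017), 215--260; arXiv:1606.05222.

\bibitem{MO2} A.~Michelangeli and A.~Ottolini, Multiplicity of self-adjoint realisations of the (2+1)-fermionic model of Ter-Martirosyan--Skornyakov type, \emph{Rep. Math. Phys.} \textbf{81} (2018); arXiv:1711.06762.

\bibitem{Min} R.~A.~Minlos, A system of three quantum particles with point-like interactions, \emph{Russian Math. Surveys} \textbf{69} (2014), 539--564.

\bibitem{MF} R.~A.~Minlos and L.~D.~Faddeev, Comment on the problem of three particles with point interactions, \emph{Sov. Phys. JETP} \textbf{14} (1962), 1315--1316.

\bibitem{MS} T.~Moser and R.~Seiringer, Stability of a fermionic $N+1$ particle system with point interactions, \emph{Commun. Math. Phys.} \textbf{356} (2017), 329--355.

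\bibitem{MS2} T.~Moser and R.~Seiringer, Stability of the $2+2$ fermionic system with point interactions, \emph{Math. Phys. Anal. Geom.} \textbf{21} (2018); arXiv:1801.07925.

\bibitem{NN} G.~Nenciu and I.~Nenciu, On confining potentials and essential self-adjointness for Schr\"odinger operators on bounded domains in $\R^n$, \emph{Ann. Henri Poincar\'e} \textbf{10} (2009), 377--394.

\bibitem{NST} Y.~Nishida, D.~T.~Son and S.~Tan, Universal Fermi gas with two- and three-body resonances, \emph{Phys. Rev. Lett.} \textbf{100} (2008), 090405.

\bibitem{STM} G.~V.~Skornyakov and K.~A.~Ter-Martirosyan, Three body problem for short range forces. I, \emph{Sov. Phys. JETP} \textbf{4} (1957), 648--661.

\bibitem{Tan} S.~Tan, Energetics of a strongly correlated Fermi gas, \emph{Ann. Phys.} \textbf{323} (2008), 2952--2970.

\bibitem{WC} F.~Werner and Y.~Castin, Unitary gas in an isotropic harmonic trap: symmetry properties and applications, \emph{Phys. Rev. A} \textbf{74} (2006), 053604.

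\end{thebibliography}

\end{document}
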